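\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fS}{\mathfrak S}
\newcommand{\orb}{\mathbb O}\newcommand{\torb}{\widetilde{\mathbb O}}
\newcommand{\cA}{\mathcal A}\newcommand{\cJ}{\mathcal J}\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}\newcommand{\Ug}{\mathcal U\mathfrak g}
\newcommand{\kk}{\mathbf k}\newcommand{\hb}{\hbar}\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\AC}{AC}\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\AOD}{AOD}\DeclareMathOperator{\Unip}{Unip}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\codim}{codim}
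\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title{Unipotent representations of covering groups and unramified orbit data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For linear and metaplectic groups, Yu identified the special unipotent representations attached to a quasi-distinguished dual orbit with admissible orbit data. We extend this correspondence to arbitrary finite covers and to a larger class of nilpotent orbits, many of them non-special. In this generality, the unipotent Harish-Chandra modules with irreducible associated variety correspond to the admissible orbit data that have no monodromy in codimension one. (Existence remains open for nonlinear groups and three exceptional orbits.) We prove that these modules are unitary, and we determine their Hodge filtrations and $K$-types. As an application we classify all genuine unipotent representations of the nonlinear cover of $\Spin(p,q)$ attached to an infinite family of orbits. Exhaustion is proved by deforming the gluing between the components of the support, without counting representations.
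\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and goals}

Vogan's form of the orbit method \cite{Vo91} predicts that an admissible vector bundle on a nilpotent $K$-orbit with small boundary quantizes to an irreducible unitary representation, whose $K$-types are the sections of the bundle. Yu \cite{Yu26} showed that part of this picture survives when the boundary contains a divisor. If $\orb$ is the Barbasch--Vogan dual of a quasi-distinguished orbit and the group is linear or metaplectic, then the associated cycle is a bijection from special unipotent representations to admissible orbit data.

Yu constructs a module for each datum, and then counts both sides to see that there are no others. This confines the theorem to groups and ideals for which such counts are available. The construction also gives only an upper bound for the $K$-types. Our goals are to find the form the theorem takes for every finite cover, to go beyond special unipotent ideals, and to compute the $K$-types exactly.

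\subsection{Summary of approach}

Following \cite{Yu26}, we work on the affinization $X$ of the universal cover of $\orb$. The support of a Harish-Chandra (HC) module lifts to a union of Lagrangian \emph{branches} in $X$. For our orbits the branches cross in pairs along divisors, which we call \emph{walls}. An admissible vector bundle is \emph{unramified} if it has no monodromy around the walls.

A module with unramified associated cycle is glued along each wall by a linear map $\delta$ with $\delta^2=0$. We must show that these maps vanish when the module is irreducible. This is not a local question, because the branches and walls can form cycles. We multiply all the maps $\delta$ by a scalar $t\neq0$. The resulting sheaf is locally isomorphic to the original one through codimension two, and an estimate on the growth of $K$-types shows that it has global sections. The composition factors of these sections cannot move with $t$. Letting $t$ tend to $0$ identifies the original module with the quantization of a single datum.

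\subsection{Previous work}

Leung and Yu \cite{LY21} quantized admissible bundles when $\partial\orb$ has codimension at least $6$. Losev and Yu \cite{LoY23} studied codimension at least $4$, including nonlinear groups. There are no walls in these settings. Geometric aspects of the codimension $2$ problem are studied by Hu \cite{Hu25,Hu26}. For classical linear groups and metaplectic groups, the bijection of \cite{Yu26} was first obtained by theta lifting by Barbasch, Ma, Sun and Zhu \cite{BMSZ25,BMSZ26}. For nonlinear spin groups, Barbasch and Tsai \cite{BT17} classified the genuine unipotent representations attached to the orbits $[3,2^{2k},1^{2n-4k-3}]$ and compared their $K$-types with sections of bundles.

Davis and Mason-Brown \cite{DMB25} proved unitarity of unipotent modules for birationally rigid orbits and for $K$-orbits without boundary divisors. In the latter case they also proved Vogan's $K$-type formula. Their Cohen--Macaulay theorem and unitarity criterion are the basis of Section~\ref{sec:unitarity}.

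Our description of a crossing is a version of the classical quiver description of regular holonomic modules with normal crossing singularities (cf.\ \cite{GGM85}). Proposition~\ref{prop:sections} is an elementary equivariant relative of the codimension-three theorem \cite{KV14,Pe14}. The idea of testing existence in codimension two comes from \cite{Lo21,LoY23}.

\subsection{Main results}\label{subsec:main}

Let $G$ be a simply connected complex simple group defined over $\R$. Let $G_\R$ be \emph{any} connected finite cover of $G(\R)$, with symmetric pair $(\g,K)$ and Cartan involution $\theta$. Let $\torb$ be the universal cover of a nilpotent orbit $\orb$, and let $\cJ=I_0(\torb)\subset\Ug$ be its unipotent ideal \cite{LMBM21}. Write $\Unip_{\torb}(\g,K)$ for the set of irreducible HC modules annihilated by $\cJ$. Write $\AOD_K(\orb)$ for the set of irreducible admissible vector bundles on the $K$-orbits in $\orb\cap\fk^\perp$, and $\AOD_K(\orb)^{ur}$ for the unramified ones (Definition~\ref{def:ur}).

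Call a positive integer \emph{good} if it is odd, for $\g=\mathfrak{so}(N)$, or even, for $\g=\mathfrak{sp}(N)$. Otherwise call it \emph{bad}. We consider two families of orbits.
\begin{enumerate}[label=(\Alph*)]
\item $\g=\mathfrak{so}(N)$ or $\mathfrak{sp}(N)$, and $\orb=\orb_\lambda$, where every good integer smaller than $\lambda_1$ occurs at least twice in $\lambda$. Here $\theta$ is conjugation by an isometry of $\C^N$, which is automatic unless $\g=\mathfrak{so}(8)$.
\item $\orb$ is the usual or metaplectic Barbasch--Vogan dual of a quasi-distinguished orbit $\check\orb$.
\end{enumerate}
In family (B), $\cJ$ is the special unipotent ideal attached to $\check\orb$ \cite[Proposition 5.5.10]{Yu26}. Its orthogonal and symplectic members lie in family (A), and for them the multiplicities in question are all even \cite[\S3.4]{Yu26}.

\begin{Thm}\label{thm:A}
Let $\orb$ belong to family {\rm(A)} or {\rm(B)}. For $M\in\Unip_{\torb}(\g,K)$, the following are equivalent:
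\begin{enumerate}[label=(\roman*)]
\item the associated variety $\AV(M)$ is irreducible;
\item the associated cycle $\AC(M)$ is irreducible;
\item $\AC(M)$ is unramified.
\end{enumerate}
The map $\AC$ is an injection from the set of these modules to $\AOD_K(\orb)^{ur}$. It is a bijection, except possibly when $G_\R$ is nonlinear and $\orb$ is $A_4+A_1$ in $E_7$, or $A_4+A_1$ or $A_4+2A_1$ in $E_8$.
\end{Thm}

In family (A), being unramified is an explicit condition on the central character (Lemma~\ref{lem:monodromy}). For an unramified bundle $\cV$ on $\orb_K$, let $H^0_{reg}(\orb_K,\cV)$ be the space of sections whose pullback to $X$ has no pole along any wall.

\begin{Thm}\label{thm:B}
Let $M$ satisfy the conditions of Theorem~\ref{thm:A}, with $\AC(M)=[\cV]\cdot\orb_K$. Then $M$ is unitarizable. Its Hodge filtration $F$ is its quantization filtration up to a shift, and
\[\gr^FM\simeq H^0_{reg}(\orb_K,\cV)\]
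as $(S\g,K)$-modules. In particular $M|_K\simeq H^0_{reg}(\orb_K,\cV)$.
\end{Thm}

In the following cases every datum is unramified, so the classification is complete. For $p,q\geqslant3$ let $\widetilde{\Spin}(p,q)$ be the cover with $K=\Spin(p,\C)\times\Spin(q,\C)$. A module or bundle is \emph{genuine} if $(-1,-1)\in K$ acts on it by $-1$.

\begin{Thm}\label{thm:C}
\leavevmode
\begin{enumerate}
\item Let $\orb$ be in family {\rm(B)}, with $G_\R=G(\R)$ for the usual duality and $G_\R$ the metaplectic group for the metaplectic duality. Then $\AC:\Unip_{\torb}(\g,K)\to\AOD_K(\orb)$ is a bijection.
\item Let $G_\R=\widetilde{\Spin}(p,q)$ and $\orb=\orb_\lambda$. Suppose that every odd positive integer smaller than $\lambda_1$ occurs in $\lambda$ with odd multiplicity at least $3$. Then
\[\AC:\Unip_{\torb}(\g,K)^{gen}\longrightarrow\AOD_K(\orb)^{gen}\]
is a bijection.
\end{enumerate}
In both cases Theorem~\ref{thm:B} applies to all these modules.
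\end{Thm}

The bijection in (1) and the unitarity of its members are the main results of \cite{Yu26}. In that case we add the Hodge filtration, the $K$-types, and a proof of exhaustion that uses no count of representations. Some results that we quote for exceptional groups \cite{FJLS23,LoY23,MY25} do rely on computer calculations.

We do not classify the modules with ramified cycle. Theorem~\ref{thm:B} fails for them. For example, the non-spherical principal series of $\SL(2,\R)$ whose infinitesimal character is half that of the trivial representation is annihilated by $\cJ$, for $\orb$ regular, and is not unitary.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} recalls unipotent ideals and fixes the sheaves we use. Section~\ref{sec:geometry} isolates the geometric property needed, called tameness, and verifies it for both families. Section~\ref{sec:adm} treats unramified bundles. Section~\ref{sec:orbit} proves the classification for an arbitrary tame orbit. Section~\ref{sec:unitarity} deals with $K$-types and unitarity, and deduces the theorems above.

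\subsection{Notation and conventions}

Put $X=\operatorname{Spec}\C[\torb]$ and $\Gamma=\pi_1(\orb)$. Let $\rho:X\to\overline\orb$ be the finite map, and let $\dim\orb=2n$. We assume $\orb\neq0$ and $\orb\cap\fk^\perp\ne\varnothing$, since otherwise there is nothing to prove. Put $\kk=\C((\hb))$. The letter $\mu$ denotes an irreducible $K$-module, on which $\Gamma$ acts trivially.

\section{Preliminaries}\label{sec:prelim}

\subsection{Unipotent ideals}

For all our orbits $X$ is smooth in codimension $2$. Let $\cA_\hb$ be the graded canonical quantization of $\C[X]$, with $\g$ and $\hb$ in degree $2$. Let $\cO_\hb$ be its $\hb$-adically complete microlocalization, which is the even quantization over $X^{reg}$. Both carry an action of $G\times\Gamma$ and a quantum co-moment map $\Phi_\hb$; see \cite[Section 5]{Yu26}. The map $\hb^{-1}\Phi_\hb$ induces a homomorphism $\Ug\to\cA_\hb[\hb^{-1}]$, and $\cJ$ is its kernel.

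The ideal $\cJ$ is maximal, with associated variety $\overline\orb$ \cite{LMBM21}, \cite[Theorem 5.0.1]{MBM23}. Hence \cite[Theorem 8.4]{Vo91} gives:
\begin{equation}\label{eq:nosmall}
\text{if $M\neq0$ is a HC module and $\cJ M=0$, then $\AV(M)$ meets $\orb$ and has dimension $n$.}
\end{equation}
Let $\cA=\cA_\hb/(\hb-1)$. The cokernel of $\Ug/\cJ\to\cA^\Gamma$ is a HC bimodule supported on $\partial\orb$, so it vanishes for the same reason. Thus
\begin{equation}\label{eq:inv}
\cA_\hb^\Gamma[\hb^{-1}]=(\Ug/\cJ)[\hb^{\pm1}].
\end{equation}

\subsection{Lattices}\label{subsec:lattices}

A \emph{lattice} on an open subset of $X$ is an $\hb$-adically complete $\cO_\hb$-module $L$ without $\hb$-torsion such that $L/\hb:=L/\hb L$ is coherent. It is \emph{equivariant} if it has a compatible $K\times\Gamma$-action whose differential is $\hb^{-1}\Phi_\hb|_\fk$. It is \emph{graded} if it also has a compatible pro-rational $\C^\times$-action.

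Over $X^{reg}$, the sheaf $\cO_\hb$ is locally $\cO_X[[\hb]]$ with a bidifferential product. Lattices therefore pass to \'etale neighbourhoods, analytic neighbourhoods and completions, by flat base change modulo each $\hb^k$. They satisfy \'etale descent, because coherent sheaves do and have no higher \'etale cohomology on affine schemes.

Let $Y\subset X^{reg}$ be a smooth $K$-stable Lagrangian, and suppose that $L/\hb$ is an $\cO_Y$-module. The operators $\hb^{-1}a$, for $a\in\cO_\hb$ with symbol vanishing on $Y$, then make $L/\hb$ a module over the differential operators twisted by $\frac12\omega_Y$. This structure is strongly $K$-equivariant if $L$ is equivariant \cite[\S6.1.3 and Proposition 6.1.8]{Yu26}. We call an $\cO_Y$-coherent module of this kind a \emph{twisted local system}. It is locally free. On a cover of a $K$-orbit, the strongly equivariant twisted local systems are the admissible vector bundles, and they form a semisimple category \cite[\S4.3]{Yu26}.

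\section{Geometry of walls}\label{sec:geometry}

\subsection{Tame orbits}

For $x\in X^{reg}$, an element of the stabilizer $\Gamma_x$ is a \emph{reflection} if its fixed space in $T_xX$ has codimension $2$.

\begin{defi}
The orbit $\orb$ is \emph{tame} if the following holds. Let $x\in X$ lie on a $G$-orbit of codimension at most $4$, and in the closure of a $G$-orbit of codimension $2$. Then $x\in X^{reg}$, and $\Gamma_x$ is generated by reflections and is isomorphic to $\fS_2$, $\fS_2\times\fS_2$ or $\fS_3$.
\end{defi}

On an orbit of codimension $2$, the group $\Gamma_x$ embeds in $\SL_2$, so tameness forces $\Gamma_x=\fS_2$. The fixed locus of a reflection contains such an orbit. Hence all reflections have order $2$.

\subsection{Branches and walls}

Let $\Lambda_0=\rho^{-1}(\orb\cap\fk^\perp)$, and let $\Lambda$ be its closure in $X$. The group $K$ has finitely many orbits on $\Lambda$, each of them Lagrangian in its $G$-orbit \cite[Corollary 5.20]{Vo91}. Let $\Lambda_c$ be the union of the $K$-orbits of codimension at most $c$ in $\Lambda$. A \emph{wall} is a $K$-orbit of codimension $1$. A \emph{branch} is the closure $Y$ in $X^{reg}$ of a $K$-orbit $Y^\circ\subset\Lambda_0$.

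Consider the lifts of $-\theta$ to $X$, as in \cite[\S6.2]{Yu26}. They are anti-symplectic and form a coset of $\Gamma$. Since $\Gamma$ acts freely on $\torb$, each $Y^\circ$ is fixed pointwise by a unique lift $\tau$, and $\tau^2=1$. Thus $Y$ is a component of the smooth Lagrangian $(X^{reg})^\tau$. The branches through a point $x\in X^{reg}$ correspond bijectively to the involutive lifts fixing $x$.

\begin{Lem}\label{lem:local}
Let $\orb$ be tame, and let $x\in\Lambda_2$ lie in the closure of a wall. Near $x$ one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item (Crossing.) There are holomorphic Darboux coordinates $u_i,u_i^*$ $(1\leqslant i\leqslant c)$ and $z_a,z_a^*$ such that
\[\Lambda=\{u_1u_1^*=\dots=u_cu_c^*=0,\ z^*=0\},\]
and $\Lambda_0$ is its smooth locus. Here $c=1$ if $x$ lies on a wall, and $c=2$ otherwise.
\item (Star.) The point $x$ is not on a wall. The branches are $Y_0,\dots,Y_l$, and the closures of the walls are locally the smooth divisors $Y_0\cap Y_i$, $1\leqslant i\leqslant l$.
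\end{enumerate}
\end{Lem}

\begin{proof}
By the equivariant Darboux theorem, $\Gamma_x$ and the lifts fixing $x$ act linearly in suitable Darboux coordinates. If $x$ lies on a wall, then $\Gamma_x=\{1,s\}$, and an involutive lift $\tau$ fixing $x$ commutes with $s$. It acts with eigenvalues $\pm1$ on the plane negated by $s$. The fixed loci of $\tau$ and $\tau s$ give (a) with $c=1$.

Now let $x$ lie on the boundary of a wall. The elements $\tau,s$ attached to that wall fix $x$. If $\Gamma_x=\fS_2$, we get (b) with $l=1$. If $\Gamma_x=\fS_2\times\fS_2$, it has exactly two reflections, and they negate orthogonal symplectic planes. Since $\tau$ commutes with one of them, it commutes with both. This gives (a) with $c=2$.

If $\Gamma_x=\fS_3$, all its automorphisms are inner, so $\tau=\tau_0w$ with $w\in\Gamma_x$ and $\tau_0$ centralizing $\Gamma_x$. Then $\tau_0^2=w^{-2}$ is central in $\fS_3$, hence trivial. The involutive lifts are $\tau_0$ and the $\tau_0s_i$, where $s_1,s_2,s_3$ are the transpositions. Two of them differ by a reflection exactly when one of them is $\tau_0$. This gives (b) with $l=3$.
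\end{proof}

\subsection{The two families}

\begin{Prop}\label{prop:A}
An orbit in family {\rm(A)} is tame, and $\codim(X^{sing},X)\geqslant6$.
\end{Prop}

\begin{proof}
Let $e\in\orb_\lambda$ and $e'\in\orb_{\lambda'}\subset\overline\orb_\lambda$. Write $m(a)$ for the multiplicity of $a$ in $\lambda$, and put $d_a=\operatorname{rk}e^a-\operatorname{rk}e'^a\geqslant0$. Then $d_0=0$, and $d_a=0$ for $a\geqslant\lambda_1$. For good $a$ the number $d_a$ is even, because $e^a$ and $e'^a$ define skew forms. The $a$-th column of $\lambda'$ exceeds that of $\lambda$ by $d_a-d_{a-1}$. Substituting this in the dimension formula \cite[Corollary 6.1.4]{CM93} gives
\[\codim(\orb_{\lambda'},\overline\orb_\lambda)=\sum_{a\text{ good}}d_a(m(a)-1)+\sum_{a\text{ bad}}d_a(m(a)+1)+\frac12\sum_{a\geqslant1}(d_a-d_{a-1})^2.\]
All terms are nonnegative. Suppose $d_a\geqslant2$ for some good $a$. The first sum is then at least $2$, and each $b=a\pm1$ contributes at least $d_b+\frac12(d_a-d_b)^2\geqslant\frac32$. So the codimension exceeds $4$.

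Otherwise the codimension is $\sum_{s\text{ bad}}d_s(m(s)+1+d_s)$. Hence, in codimension at most $4$, $\lambda'$ arises from $\lambda$ by the replacements
\[[s+1,s^{m(s)},s-1]\rightsquigarrow[s^{m(s)+2}],\qquad s\in\Sigma.\]
Here $\Sigma$ consists of one bad integer with $m(s)\in\{0,2\}$, or of two with $m(s)=0$. In particular, all degenerations of codimension $2$ have Kraft--Procesi type (a). As $\lambda$ is not very even, $\overline\orb$ is normal \cite{KP82}, and its Slodowy slices are irreducible.

The reductive centralizer of $e'$ contains $\prod_{s\in\Sigma}\Sp(m(s)+2)$. If $e_s$ is a minimal nilpotent element of the $s$-th factor, then $e'+\sum e_s\in\orb_\lambda$ by the Clebsch--Gordan rule. Comparing dimensions, the slice at $e'$ is the closure of the set of these elements. It is therefore $\prod_{s\in\Sigma}\C^{m(s)+2}/\{\pm1\}$.

The smooth locus of the slice has fundamental group $\{\pm1\}^\Sigma$. Its $s$-th generator maps to the class of the isometry that acts by $-1$ on the Jordan blocks $[s+1,s-1]$ and trivially on the others. These classes are independent in the component group of the centralizer of $e$ in the isometry group. So each component of the preimage of the slice in $X$ is $\prod_s\C^{m(s)+2}$, with stabilizer $\{\pm1\}^\Sigma$. When $m(s)=2$, the slice meets no orbit of codimension $2$. Both assertions follow.
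\end{proof}

\begin{Prop}\label{prop:B}
An orbit in family {\rm(B)} is tame. It satisfies $\codim(X^{sing},X)\geqslant6$ unless it is one of the three orbits named in Theorem~\ref{thm:A}. Those three have $\codim(\partial\orb,\overline\orb)=4$.
\end{Prop}

\begin{proof}
The codimension statements are \cite[Theorem 3.5.5 and Table 1]{Yu26}. For tameness we may assume that $\g$ is exceptional and that $\partial\orb$ has codimension $2$. By the same theorem, all orbits of codimension at most $4$ lie in the special piece of $\orb$. The slice to the minimal orbit of that piece is $(\mathfrak h\oplus\mathfrak h^*)/\fS_m$, where $\mathfrak h$ is the reflection representation \cite[Main Theorem]{FJLS23}. Moreover $\Gamma=\fS_m$, and the preimage of the slice in $X$ is $\mathfrak h\oplus\mathfrak h^*$ \cite{JLSY26}, \cite[Lemma 3.5.2]{Yu26}. The relevant stabilizers are thus parabolic subgroups of $\fS_m$ of rank $1$ or $2$.
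\end{proof}

\begin{Lem}\label{lem:separate}
In families {\rm(A)} and {\rm(B)}, the two branches through a wall lie over different $K$-orbits of $\orb\cap\fk^\perp$.
\end{Lem}

\begin{proof}
Otherwise $\tau s=\gamma\tau\gamma^{-1}$ for some $\gamma\in\Gamma$, so that $s=(\tau^{-1}\gamma\tau)\gamma^{-1}$. In the exceptional cases the right side is an even permutation, whereas $s$ is a transposition. In family (A), $\Gamma$ embeds in the abelian component group taken in the isometry group \cite[Corollary 6.1.6]{CM93}. Isometries and dilations therefore act trivially on $\Gamma$. So does $\tau$, and we would get $s=1$.
\end{proof}

\section{Unramified admissible vector bundles}\label{sec:adm}

\subsection{Definitions}

Let $\cV$ be an admissible bundle on $\orb\cap\fk^\perp$, and let $Y$ be a branch. After a local choice of $\omega_Y^{1/2}$ on $Y$, the bundle $\rho^*\cV\otimes\omega_Y^{-1/2}$ on $Y^\circ$ is flat.

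\begin{defi}\label{def:ur}
The bundle $\cV$ is \emph{unramified} if, for every branch $Y$, this flat bundle has trivial monodromy around every wall in $Y$.
\end{defi}

The flat bundle is trivialized by a finite \'etale cover, since on $K/K_y^\circ$, for $y\in Y^\circ$, an admissible bundle is a multiple of a square root of the canonical bundle. If $\cV$ is unramified, purity of the branch locus shows that $\rho^*\cV|_{Y^\circ}$ extends uniquely to a twisted local system $\overline\cV_Y$ on $Y$. Put $\overline\cV=\bigoplus_Y\overline\cV_Y$ and
\[H^0_{reg}(\orb_K,\cV)=H^0(\Lambda_1,\overline\cV)^\Gamma\subset H^0(\orb_K,\cV)\]
when $\cV$ is supported on $\orb_K$.

\begin{Rem}
This space has a description that does not mention $X$. A section $f$ of $\cV$ is a half-form with values in a unitary flat bundle, so $|f|^4$ is a measure on $\orb_K$. The section lies in $H^0_{reg}$ exactly when this measure is locally finite along the boundary orbits of codimension one.
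\end{Rem}

\subsection{Monodromy in classical Lie algebras}

Let $\orb$ be in family (A). Let $x$ lie on a wall $W$, and complete $e'=\rho(x)$ to a normal $\mathfrak{sl}_2$-triple. In the notation of Proposition~\ref{prop:A}, we have $\Sigma=\{s\}$ and $m(s)=0$. The slice in $X$ at $x$ is the standard representation $\C^2$ of the factor $R=\Sp(2)$. It meets $\Lambda$ in two lines, so $R^\theta$ is the torus having these as weight lines. Let $r:\C^\times\to R^\theta$ be an isomorphism. Lift the loop $r(e^{i\phi})$, $0\leqslant\phi\leqslant2\pi$, to a path in $K$ starting at $1$, and let $z_W\in\ker(K\to G)$ be its endpoint. Put
\[w_s=\begin{cases}\#\{\text{odd parts of $\lambda$ smaller than $s$}\},&\g=\mathfrak{so}(N),\\ \#\{\text{even parts of $\lambda$ larger than $s$}\},&\g=\mathfrak{sp}(N),\end{cases}\]
where parts are counted with multiplicity.

\begin{Lem}\label{lem:monodromy}
Suppose $\ker(K\to G)$ acts on $\cV$ by a character $\chi$. Then the monodromy around $W$, in either branch, is the scalar $(-1)^{w_s}\chi(z_W)^{\pm1}$.
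\end{Lem}

\begin{proof}
For $y\in Y^\circ\cap\C^2$, the loop $r(e^{i\phi})y$ is a meridian of $W$. Near $x$, choose a nowhere vanishing top form $\Omega$ on $Y$ that is an eigenvector of $r(S^1)$, say of weight $w$. Since $\cV$ is strongly equivariant, the lifted path acts by parallel transport on the flat factor and by $e^{iw\phi/2}$ on $\Omega^{1/2}$. So the monodromy is $(-1)^w\chi(z_W)^{\pm1}$.

Modulo $2$, $w$ is the number of odd weights on the Lagrangian $T_xY$. This number is half the dimension of the $(-1)$-eigenspace of $r(-1)$ on $T_xX=\C^2\oplus[\g,e']$. Write $\C^N=E_0\oplus E_1$, where $E_0$ carries the blocks $[s,s]$. The partition $\lambda^1$ of $E_1$ is $\lambda$ with $s+1$ and $s-1$ removed. The $(-1)$-eigenspace in $\g$ is $E_0\otimes E_1$, and $\operatorname{ad}e'$ has rank $2\sum_{a\in\lambda^1}(sa-\min(a,s))$ on it. Hence
\[w\equiv1+\sum_{a\in\lambda^1}\bigl(sa-\min(a,s)\bigr)\equiv w_s\pmod2.\qedhere\]
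\end{proof}

\begin{Prop}\label{prop:allur}
In case {\rm(1)} of Theorem~\ref{thm:C}, every admissible bundle is unramified. In case {\rm(2)}, every genuine admissible bundle is unramified.
\end{Prop}

\begin{proof}
Case (1) is \cite[Proposition 6.3.1]{Yu26} when $\codim(X^{sing},X)\geqslant6$. Otherwise there are no walls.

In case (2), $s$ is even, and each of the $s/2$ odd integers below $s$ has odd multiplicity. So $w_s\equiv s/2$. The weight $1$ space of $r$ in $\C^p\oplus\C^q$ is a Jordan block of $e'$ of size $s$, compatible with the direct sum. Since $e'$ exchanges the two summands, this block meets each of them in dimension $s/2$. Thus $r$ rotates $s/2$ planes in each summand, and $z_W=(-1,-1)^{s/2}$. The monodromy of a genuine bundle is therefore $(-1)^{s/2}(-1)^{s/2}=1$.
\end{proof}

\begin{Ex}
Let $\lambda$ be as in case (2), with only odd parts and all multiplicities odd. Sign each row so that it has an even number of boxes in $\C^p$. The connected reductive centralizer $\prod_a\SO(m(a))$ is semisimple. It acts on $\C^p$ with even multiplicities, so it lifts to $\Spin(p)$. Hence this $K$-orbit carries genuine admissible bundles. For instance, $\lambda=[3^3,1^3]$ gives $(p,q)=(6,6)$, and $\lambda=[5,3^3,1^3]$ gives $(8,9)$. Case (2) also allows even parts, and the orbit is non-special whenever $2$ is a part.
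\end{Ex}

\section{Coadjoint orbit method for tame orbits}\label{sec:orbit}

Throughout this section $\orb$ is tame. Write $j$ for the inclusion of $\Lambda_0$ in $\Lambda$. Let $L^\circ$ be an equivariant lattice on $\torb$. There the ideal of $\Lambda_0$ is generated by $\fk$, so $L^\circ/\hb=\rho^*\cV$ for an admissible bundle $\cV$. An \emph{extension} of $L^\circ$ over an open subset of $\Lambda$ is a lattice $L\subset j_*L^\circ$ on that subset, restricting to $L^\circ$, such that $L/\hb\to j_*\rho^*\cV$ is injective. An extension is saturated: $L\cap\hb j_*L^\circ=\hb L$.

\subsection{Harish-Chandra modules as global sections}

For an equivariant extension $L$ over $\Lambda_1$, put
\[H_\mu(L)=\Hom_{K\times\Gamma}\bigl(\mu,H^0(\Lambda_1,L)\bigr)[\hb^{-1}].\]
It is a $(\Ug)^K$-submodule of the analogous space $H_\mu(L^\circ)$ formed over $\Lambda_0$. The latter has finite dimension over $\kk$, because $\mu$ has finite multiplicity in $H^0(\Lambda_0,\rho^*\cV)$. If $L$ is graded, let $H^0(\Lambda_1,L)^{fin}$ be the $\C^\times$-finite part, and put
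\[\sH(L)=\bigl(H^0(\Lambda_1,L)^{fin}\bigr)^\Gamma/(\hb-1).\]

\begin{Lem}\label{lem:H}
The module $\sH(L)$ is a HC module annihilated by $\cJ$. It has a good filtration with $\gr\sH(L)\subset H^0(\Lambda_1,L/\hb)^\Gamma$. In particular $\AC(\sH(L))\leqslant[\cV]$. Moreover $H_\mu(L)\simeq\Hom_K(\mu,\sH(L))\otimes\kk$.
\end{Lem}

\begin{proof}
The sheaf $L/\hb$ has pure dimension $n$, and $\Lambda\setminus\Lambda_1$ has codimension at least $2$. So $H^0(\Lambda_1,L/\hb)$ is finitely generated over $\C[X]$ \cite[IV, 5.11.1]{EGA}. For $P=H^0(\Lambda_1,L)^{fin}$, the quotient $P/\hb$ embeds in this module. As $P$ is $\hb$-adically separated, its grading is bounded below, and $P$ is finitely generated. Finally, $\Hom_{K\times\Gamma}(\mu,H^0(\Lambda_1,L))$ is a finite free $\C[[\hb]]$-module with a pro-rational $\C^\times$-action, so it has a homogeneous basis.
\end{proof}

\begin{Lem}\label{lem:M}
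Each $M\in\Unip_{\torb}(\g,K)$ is isomorphic to $\sH(L)$ for a graded equivariant extension $L$ defined over all of $\Lambda$, with $L^\circ/\hb=\rho^*\cV$ and $\AC(M)=[\cV]$.
\end{Lem}

\begin{proof}
Put $\widetilde M=\cA_\hb[\hb^{-1}]\otimes_{\Ug}M$. By \eqref{eq:inv}, $\widetilde M^\Gamma=M[\hb^{\pm1}]$. Let $P_0$ be the $\cA_\hb$-span of a nonzero finite-dimensional $K$-stable subspace of $M$. Let $P\supset P_0$ be the largest submodule of $\widetilde M$ with the same microlocalization to $\torb$.

We check that $P$ is finitely generated. Each graded piece of $\widetilde M$ is a HC module annihilated by $\cJ$. By \eqref{eq:nosmall}, all its nonzero submodules have Gelfand--Kirillov dimension $n$. Such a module has a good filtration whose associated graded has no nonzero submodule of smaller dimension \cite[Appendix IV, \S4]{Bj93}. Apply this in degrees $0$ and $1$, and let $P_1\subset\widetilde M$ be the sum of the two Rees modules, shifted so that $P_0\subset P_1$. Then $\widetilde M/P_1$ has no nonzero submodule supported on $\partial\orb$. Hence $P\subset P_1$.

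Let $L$ be the microlocalization of $P$. It is an extension of $L^\circ$ by maximality of $P$. Since $P^\Gamma$ is the Rees module of a good filtration of $M$, we have $\AC(M)=[\cV]$. Thus the inclusion $M\subset\sH(L)$ is an equality, by Lemma~\ref{lem:H} and \eqref{eq:nosmall}.
\end{proof}

\subsection{Quantization of branches}

We use the following result of \cite{LY21,Yu24}, in the form given in \cite[Theorems 6.1.5 and 6.1.7, Proposition 6.1.8]{Yu26}. A strongly equivariant twisted local system on a smooth closed conical Lagrangian in $X^{reg}$, with a solid $\C^\times$-action, is the reduction of a graded equivariant lattice. Solid actions on irreducible admissible bundles are constructed in \cite[\S4.3.4]{Yu26}.

For unramified $\cV$, apply this to the irreducible summands of $\cV$, using one branch in each $\Gamma$-orbit and its stabilizer in $K\times\Gamma$. We obtain a graded equivariant lattice
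\[Q=Q(\cV)=\bigoplus_YQ_Y\quad\text{on }X^{reg},\qquad Q_Y/\hb=\overline\cV_Y.\]
It is an extension of $Q^\circ=Q|_{\torb}$. The module $\sH(Q(\cV))$ is Yu's quantization of $\cV$, and the filtration of Lemma~\ref{lem:H} is its \emph{quantization filtration}.

\begin{Lem}\label{lem:hom}
Let $Y'$ be a branch or its open orbit. Let $L_1,L_2$ be $K$-equivariant lattices whose reductions are vector bundles of ranks $r_1,r_2$ on $Y'$.
\begin{enumerate}
\item In holomorphic quantum Darboux coordinates with $Y'=\{z^*=0\}$, we have $L_i\simeq\cO_{Y'}^{\,r_i}[[\hb]]$, where $z_a^*$ acts as $\hb\,\partial/\partial z_a$.
\item In the \'etale topology, $\mathcal Hom(L_1,L_2)$ is a local system of free $\C[[\hb]]$-modules of rank $r_1r_2$, with finite monodromy. Its reduction is the sheaf of flat maps $L_1/\hb\to L_2/\hb$.
\end{enumerate}
\end{Lem}

\begin{proof}
Locally, the formal neighbourhood of $Y'$ retracts onto $Y'$. Lifting a basis of $L_i/\hb$ then identifies $L_i$ with $\cO_{Y'}^{\,r_i}[[\hb]]$. The module structure, the transition maps and the $K$-action are given in each order of $\hb$ by algebraic differential operators.

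In quantum Darboux coordinates, $L_i$ is free over the commutative algebra of functions of $z$ and $\hb$. The operators $\hb^{-1}z_a^*$ define a flat connection on it. Solving for flat sections order by order gives (1). Homomorphisms are then constant matrices, so the analytic sheaf $\mathcal Hom(L_1,L_2)$ is a local system with the stated rank and reduction.

Homomorphisms commute with $\fk$. Hence parallel transport along a path $k(\phi)y$ is the action of $k(\phi)$. The monodromy on $Y^\circ$ therefore factors through $\pi_0(K_y)$, and the monodromy on $Y'$ is finite. On $K/K_y^\circ$ every homomorphism is $K$-invariant. Modulo $\hb^k$, its coefficients at a variable point $gy$ are obtained from finitely many Taylor coefficients at $y$, by formulas algebraic in $g\in K$. So the coefficients are algebraic functions. Being holomorphic on a finite \'etale cover of $Y'$, they are regular there. This proves (2).
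\end{proof}

It follows that an equivariant lattice $L^\circ$ with unramified reduction $\rho^*\cV$ is isomorphic to $Q(\cV)^\circ$. Indeed, the identity of $\rho^*\cV$ is flat, and it lifts because the monodromy is finite. The lift is $K$-equivariant because $K$ is connected, and we may average it over $\Gamma$. We do not need this isomorphism to respect gradings.

\subsection{Existence of sections}

\begin{Prop}\label{prop:sections}
Let $L\ne0$ be an equivariant extension over $\Lambda_1$, not necessarily graded. Suppose that every point of $\Lambda_2\setminus\Lambda_1$ has a Zariski neighbourhood, or an \'etale neighbourhood in $X^{reg}$, over which $L$ extends to a lattice. Then $H_\mu(L)\neq0$ for some $\mu$.
\end{Prop}

\begin{proof}
For an equivariant sheaf $F$ on $\Lambda_2$, let $h^i_\mu(F)$ be the multiplicity of $\mu$ in $H^i(\Lambda_2,F)^\Gamma$.

\emph{Step 1: growth.} Fix a faithful self-dual $K$-module $B$ containing $\C$ and $\g$. For a rational $K$-module $E$, let $E_{\leqslant r}$ be the sum of the isotypic components whose types occur in $B^{\otimes r}$. If $E$ is a finitely generated $(S\g,K)$-module with $n$-dimensional support, applying $S^{\leqslant r}\g$ to generators shows that $\dim E_{\leqslant r}\geqslant Cr^n$ for some $C>0$ and all large $r$.

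Now let $E$ be the space of sections of a homogeneous bundle on $K/H$. The elements of $E_{\leqslant r}$ are vector-valued polynomials of degree at most $r$ on $K\subset\End B$. They are determined by their restrictions to a subvariety of dimension $\dim K/H$ that dominates $K/H$. So $\dim E_{\leqslant r}=O(r^{\dim K/H})$. Filtering by orbits and by powers of their ideals, we get the bound $O(r^d)$ for the sections of any equivariant coherent sheaf on $\Lambda$ or $\Lambda_2$ with $d$-dimensional support.

\emph{Step 2.} Let $F\neq0$ be an equivariant coherent subsheaf of $j_*\rho^*\cV$ on $\Lambda_2$. We claim that $h^1_\mu(F)$ is always finite, and that $h^0_\mu(F)>h^1_\mu(F)$ for some $\mu$.

The module $E=H^0(\Lambda_1,F)$ is finitely generated, as in Lemma~\ref{lem:H}. Let $\widetilde E$ be its sheaf. It has pure dimension $n$, and it has depth at least $2$ at the generic points of $\Lambda_2\setminus\Lambda_1$. By equivariance it is Cohen--Macaulay on $\Lambda_2$. Since $\Lambda\setminus\Lambda_2$ has codimension at least $3$, Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2} shows that $H^1(\Lambda_2,\widetilde E)$ is finitely generated. It is supported on $\Lambda\setminus\Lambda_2$. The sheaf $T=\widetilde E|_{\Lambda_2}/F$ has support of dimension at most $n-2$, and
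\[0\to H^0(F)\to E\to H^0(T)\to H^1(F)\to H^1(\Lambda_2,\widetilde E)\]
is exact. The module $E^\Gamma$ has $n$-dimensional support, since $\Gamma$ acts freely on $\Lambda_0$. The claim now follows from Step 1.

\emph{Step 3.} Let $i:\Lambda_1\to\Lambda_2$ be the inclusion. Put $\mathcal F_k=i_*(L/\hb^k)$, and let $F_k$ be its image in the coherent sheaf $F_1=i_*(L/\hb)$. The $F_k$ form a decreasing chain of equivariant coherent sheaves that agree on $\Lambda_1$. If $L'$ is a local lattice extending $L$, then every $F_k$ contains the image of $L'/\hb$. So the length of $F_1/F_k$ is bounded at the generic point of each orbit of codimension $2$. By equivariance the chain stabilizes, say at $F$. Choose $\mu$ for $F$ as in Step 2.

The sequences $0\to\mathcal F_{k-1}\xrightarrow{\hb}\mathcal F_k\to F_k\to0$ give
\[h^0_\mu(\mathcal F_k)\geqslant\sum_{l\leqslant k}\bigl(h^0_\mu(F_l)-h^1_\mu(F_l)\bigr),\]
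and the right side tends to infinity. On the other hand, $h^0_\mu(\mathcal F_k)=\sum_{l\leqslant k}\dim I_l$, where $I_l$ is the image of $\Hom_{K\times\Gamma}(\mu,H^0(\mathcal F_l))$ in $\Hom_{K\times\Gamma}(\mu,H^0(F_1))$. The finite-dimensional spaces $I_l$ decrease, so their intersection is nonzero. By the Mittag-Leffler property, a nonzero element of the intersection lifts to $H^0(\Lambda_1,L)$.
\end{proof}

\subsection{Gluing along walls}\label{subsec:gluing}

Fix an unramified $\cV$, put $Q=Q(\cV)$, and let $L$ be an equivariant extension of $Q^\circ$ over $\Lambda_2$. We compare the subsheaves
\[\cN=L[\hb^{-1}],\qquad\cS=Q[\hb^{-1}]\qquad\text{of}\qquad\cR=(j_*Q^\circ)[\hb^{-1}].\]
By Lemma~\ref{lem:hom}, on a small \'etale neighbourhood of a point $x\in X^{reg}$ we have $\End(Q_Y)[\hb^{-1}]=\End_\kk(V_Y)$, where $V_Y$ has dimension $\operatorname{rk}\overline\cV_Y$. In quantum Darboux coordinates $V_Y$ is the space of constant sections. The elements of $\prod_{Y\ni x}\End_\kk(V_Y)$ act on $\cR$, and we call them \emph{constant} endomorphisms. Hats denote completion at $x$, carried out modulo each $\hb^k$ before taking the limit and inverting $\hb$.

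\begin{Lem}\label{lem:member}
Let $U$ be an \'etale or analytic open set over $\Lambda_1$ in which the preimage of the walls is connected. A section $f$ of $j_*Q^\circ$ on $U$ lies in $L$ as soon as its expansion at one wall point lies in $\widehat L$. The same holds for $Q$.
\end{Lem}

\begin{proof}
The quotient $j_*(Q^\circ/\hb^k)/(L/\hb^k)$ has an exhaustive increasing filtration whose subquotients are equivariant coherent sheaves on the walls. These are vector bundles. The image of $f$ vanishes near the given point by faithful flatness, hence it vanishes on all of $U$. This holds for every $k$.
\end{proof}

Let $x$ be a crossing as in Lemma~\ref{lem:local}(a). Lift the coordinates to quantum Darboux coordinates, with $[u_i^*,u_i]=\hb$. The branches $Y_I$ are indexed by the subsets $I\subset\{1,\dots,c\}$. The coordinates on $Y_I$ are $z$ and $y_1,\dots,y_c$, where $y_i=u_i^*$ for $i\in I$ and $y_i=u_i$ otherwise. Thus $u_i^*$ acts as $\hb\,\partial/\partial y_i$ if $i\notin I$, and $u_i$ acts as $-\hb\,\partial/\partial y_i$ if $i\in I$. Put $V=\bigoplus_IV_I$, and write $\triangle$ for symmetric difference.

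\begin{Lem}\label{lem:arrows}
There are unique $\kk$-linear maps $\delta_1,\dots,\delta_c:V\to V$ with
\[\delta_iV_I\subset V_{I\triangle\{i\}},\qquad\delta_i^2=0,\qquad\delta_i\delta_l=\delta_l\delta_i,\]
such that $\widehat\cN$ contains the elements
\[E(v)=\sum_{J\subset\{1,\dots,c\}}\Bigl(\prod_{i\in J}\delta_i\Bigr)(v)\ \prod_{i\in J}y_i^{-1},\qquad v\in V_I.\]
The term indexed by $J$ is a section on $Y_{I\triangle J}$. These elements generate $\widehat\cN$.
\end{Lem}

\begin{proof}
The module $\widehat L$ is a finitely generated saturated submodule of
\[\bigoplus_I\C[[y,z]][(y_1\cdots y_c)^{-1}][[\hb]]^{\oplus\dim V_I}.\]
By saturation it is stable under $e_i=\hb^{-1}u_iu_i^*$ and under $\partial/\partial z_a$. The eigenvalue of $e_i$ is $k$ on $u_i^k$ and $-k-1$ on $(u_i^*)^k$. For $\nu\in\Z^c$, each branch therefore carries exactly one monomial in $y$ of weight $\nu$. This monomial is regular only on the branch $I(\nu)=\{i:\nu_i<0\}$.

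Let $L_\nu\subset\widehat L$ consist of the elements of weight $\nu$ that are independent of $z$, and put $\cN_\nu=L_\nu[\hb^{-1}]$. Modulo $\hb^k$, the module $\widehat L$ has poles of bounded order, is closed, and is stable under $e_i$ and $z_a\partial/\partial z_a$. So it contains the weight components of its elements. Differentiating in $z$, we see that every coefficient of an element of $\widehat L$ lies in some $L_\nu$. The $L_\nu$ generate $\widehat L$, since submodules of $\widehat L$ are closed.

Suppose $I(\nu)=I(\nu')$. A suitable monomial in the $u_i,u_i^*$ then maps $\cN_\nu$ isomorphically onto $\cN_{\nu'}$, and multiplies the coefficient on each branch by a nonzero scalar.

Now choose $\nu$ so that its monomial on $Y_I$ is $(y_1\cdots y_c)^b$, with $b$ large. As $L=Q$ on $\Lambda_0$, the module $\widehat L/\hb$ contains all constant vector multiples of this monomial on $Y_I$, extended by zero. The monomials of weight $\nu$ on the other branches have a pole of order $b+1$, so they do not occur in $\widehat L/\hb$. Hence the projection $\cN_\nu\to V_I$ is bijective. By the previous paragraph, this holds whenever $I(\nu)=I$.

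So for each $v\in V_I$ there is a unique element of $\widehat\cN$ of the form $E(v)=\sum_J\delta_J(v)\prod_{i\in J}y_i^{-1}$ with $\delta_\varnothing=1$, and these elements generate $\widehat\cN$. Write $\delta_i=\delta_{\{i\}}$. Apply to $E(v)$ whichever of $u_i,u_i^*$ vanishes on $Y_I$. This kills the terms with $i\notin J$ and multiplies the others by $y_i$. By uniqueness the result is $E(\delta_iv)$. Comparing coefficients gives $\delta_J\delta_i=\delta_{J\cup\{i\}}$ for $i\notin J$, and $\delta_J\delta_i=0$ for $i\in J$.
\end{proof}

When $c=2$, Lemma~\ref{lem:member} shows that the $E(v)$ are sections of $\cN$ along the walls in a polydisc about $x$. At a nearby point of the wall between $Y_I$ and $Y_{I\triangle\{i\}}$, the element $E(v)$ restricts to $v+\delta_i(v)y_i^{-1}$. So the gluing map at that point, in the translated coordinates, is the restriction of $\delta_i$.

Now let $x$ lie on a wall, and write $\delta=\delta_1$. Call a constant idempotent $\pi$ \emph{adapted} if it preserves $Q$ and
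\begin{equation}\label{eq:adapted}
(1-\pi)\cN\subset\cS,\qquad\pi\cS\subset\cN.
\end{equation}
This notion does not depend on coordinates.

\begin{Lem}\label{lem:adapted}
Adapted idempotents exist near $x$. If $\pi$ is adapted, then $\pi\delta=\delta$, $\delta\pi=0$ and $\cN\cap\pi\cR\subset\cS$.
\end{Lem}

\begin{proof}
We have $(1-\pi)E(v)\in\widehat\cS$ if and only if $(1-\pi)\delta v=0$. We have $\pi v\in\widehat\cN$ if and only if $\delta\pi v=0$. By Lemma~\ref{lem:member}, \eqref{eq:adapted} is thus equivalent to $\pi\delta=\delta$ and $\delta\pi=0$. Since $\delta^2=0$, any constant projection onto $\delta V$ satisfies these equations. It can be chosen to preserve $Q$, because a saturated submodule of a finite free $\C[[\hb]]$-module is a direct summand.

Each coefficient of an element of $\widehat\cN\cap\pi\widehat\cR$ is obtained by applying a monomial in $u_1,u_1^*$ to some $E(v)$ with $v\in\pi V$. For such $v$ we have $E(v)=v$, so there are no poles.
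\end{proof}

\subsection{Rescaling the gluing}

For $t\in\C^\times$ and adapted $\pi$, put $g_t=t\pi+(1-\pi)$. Then $g_t\delta g_t^{-1}=t\delta$.

\begin{Prop}\label{prop:rescale}
The local lattices $g_tL$ glue with $Q^\circ$ to an equivariant extension $L(t)$ of $Q^\circ$ over $\Lambda_1$. It satisfies the hypothesis of Proposition~\ref{prop:sections}.
\end{Prop}

\begin{proof}
A constant automorphism commuting with $\delta$ permutes the elements $E(v)$. It therefore preserves $\cN$, by Lemma~\ref{lem:member}. Hence $g_t\cN$ does not depend on $\pi$, and neither does $g_tL=g_t\cN\cap j_*Q^\circ$. These lattices descend to an extension $L(t)$. It is equivariant because $K\times\Gamma$ preserves adaptedness. Put $\cN(t)=L(t)[\hb^{-1}]$.

More generally, let $g$ be a constant automorphism with $g\delta g^{-1}=t\delta$ at one wall point. Then $g\cN=\cN(t)$ there. By Lemma~\ref{lem:member} this equality is an open and closed condition along the wall, so it holds on the connected piece of the wall through that point.

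Let $x\in\Lambda_2\setminus\Lambda_1$. If $x$ is not in the closure of a wall, then $L$ itself extends $L(t)$ near $x$. Otherwise choose an \'etale neighbourhood of $x$ on which the constant endomorphisms are defined. Shrink it so that the branches and their pairwise intersections are irreducible and contain $x$. We construct a constant automorphism $g$ such that $g\cN=\cN(t)$ along all the walls of this neighbourhood.

\emph{Star.} For each $i\geqslant1$, choose a wall point on $Y_0\cap Y_i$, with gluing map $\delta$. Write $V_{Y_i}=\delta V_{Y_0}\oplus C_i$. Let $g$ act by $1$ on $V_{Y_0}$, by $t$ on $\delta V_{Y_0}$, and by $t^{-1}$ on $C_i$. Since $\delta^2=0$, we have $g\delta g^{-1}=t\delta$ at each chosen point.

\emph{Crossing with $c=2$.} By Lemma~\ref{lem:arrows}, $V$ is a $(\Z/2)^2$-graded module over $\kk[\delta_1,\delta_2]/(\delta_1^2,\delta_2^2)$. A graded complement to $\ker\delta_1\delta_2$ generates a free submodule. The algebra is self-injective, so this submodule has a graded complement $V'$, and $\delta_1\delta_2V'=0$. Give the free part its $\Z$-grading by degree in the $\delta_i$. In $V'$, put $\delta_1V'+\delta_2V'$ in degree $1$ and a graded complement in degree $0$. Both $\delta_i$ now have degree $1$. Let $g$ act by $t^k$ in degree $k$. Then $g\delta_ig^{-1}=t\delta_i$ for $i=1,2$.

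In both cases put $L'=g\cN\cap j_*Q^\circ$. It restricts to $L(t)$ on $\Lambda_1$. For large $k$ it lies between $\hb^kgL$ and $\hb^{-k}gL$, and $L'/\hb^kgL$ is the kernel of the map of quasi-coherent modules
\[\hb^{-k}gL/\hb^kgL\longrightarrow j_*(\hb^{-k}gQ^\circ/Q^\circ).\]
So $L'$ is a lattice.
\end{proof}

\subsection{Exhaustion}

\begin{Thm}\label{thm:tame}
Let $\orb$ be tame. If $M\in\Unip_{\torb}(\g,K)$ has unramified associated cycle $[\cV]$, then $\cV$ is irreducible and $M\simeq\sH(Q(\cV))$. If $\codim(X^{sing},X)\geqslant6$, then every element of $\AOD_K(\orb)^{ur}$ is the associated cycle of such a module.
\end{Thm}

\begin{proof}
Let $\cV'$ be irreducible and unramified. By Lemma~\ref{lem:H} and \eqref{eq:nosmall}, the module $\sH(Q(\cV'))$ is either zero or irreducible with cycle $[\cV']$. If $\codim(X^{sing},X)\geqslant6$, then $\Lambda_2\subset X^{reg}$, and the module is nonzero by Proposition~\ref{prop:sections}. This proves the last assertion. For the first, it suffices to show that $M$ is a composition factor of $\sH(Q)$, where $Q=Q(\cV)$.

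Write $M=\sH(L)$ as in Lemma~\ref{lem:M}, and identify $L^\circ$ with $Q^\circ$. By Propositions~\ref{prop:rescale} and~\ref{prop:sections}, for each $t\in\C^\times$ some $H_\mu(L(t))$ is nonzero. There are only countably many $\mu$. So we can fix $\mu$ such that $H_\mu(L(t))\neq0$ for infinitely many $t$.

Put $C=H_\mu(Q^\circ)$. On each wall choose one point $x$ and an adapted idempotent $\pi_x$. For $t\in\C$, let $C(t)\subset C$ consist of the maps all of whose values $f$ satisfy
\begin{equation}\label{eq:pencil}
(1-\pi_x)f\in\cS_x,\qquad\pi_xf+t(1-\pi_x)f\in\cN_x
\end{equation}
at each chosen point. For $t\neq0$ the second condition says that $f\in g_t\cN_x$, and it implies the first by \eqref{eq:adapted}. By $K$-equivariance, $C(t)=H_\mu(L(t))$. For $t=0$, Lemma~\ref{lem:adapted} gives $f\in\cS_x$. Thus Lemma~\ref{lem:H} yields
\[C(1)\simeq\Hom_K(\mu,M)\otimes\kk,\qquad C(0)\subset H_\mu(Q)\simeq\Hom_K(\mu,\sH(Q))\otimes\kk.\]

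The conditions \eqref{eq:pencil} say that $C(t)=\ker(\alpha+t\beta)$, for linear maps $\alpha,\beta$ from $C$ to a finite-dimensional $\kk$-space. Let $D$ be the kernel of $\alpha+t\beta$ on $C\otimes_\kk\kk[t]$. It is a direct summand. Its fibre $D_t$ lies in $C(t)$, with equality for all but finitely many $t$. Hence $D\neq0$, and $D$ is stable under $(\Ug)^K$.

The characteristic polynomial of $a\in(\Ug)^K$ on $D$ divides its characteristic polynomial on $C$, so it is independent of $t$. Therefore $D_0$ and $D_1$ have the same composition factors. The nonzero $(\Ug)^K$-module $\Hom_K(\mu,M)$ is simple, and it determines $M$ among irreducible $(\g,K)$-modules \cite{LM73}. It follows that $D_1=C(1)$ and that $\Hom_K(\mu,M)$ is a composition factor of $\Hom_K(\mu,\sH(Q))$. So $M$ is a composition factor of $\sH(Q)$.
\end{proof}

\section{\texorpdfstring{$K$}{K}-types and unitarity}\label{sec:unitarity}

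\subsection{Hodge filtrations}

We use two results of Davis and Mason-Brown. Both hold for nonlinear groups.

\begin{Thm}[{\cite[Theorems 1.5 and 1.8]{DMB25}}]\label{thm:DMB}
Let $M$ be an irreducible $(\g,K)$-module whose annihilator is maximal and very weakly unipotent. Then the associated graded of its Hodge filtration is Cohen--Macaulay. If moreover $M$ is Hermitian and $\AC(M)$ is irreducible, then $M$ is unitary.
\end{Thm}

\begin{Prop}\label{prop:hodge}
Let $\orb$ be tame and $\cJ$ very weakly unipotent. Then the conclusions of Theorem~\ref{thm:B} hold for every $M\in\Unip_{\torb}(\g,K)$ with unramified associated cycle.
\end{Prop}

\begin{proof}
By Theorem~\ref{thm:tame}, $M=\sH(Q)$, where $Q=Q(\cV)$ and $\cV$ is irreducible.

\emph{The filtrations.} We follow the strategy of \cite{DMB25}. Let $P,P'\subset M[\hb^{\pm1}]$ be the Rees modules of the quantization and Hodge filtrations. Shift them so that $P'\subset P$ and $P'\not\subset\hb P$. The map $P'/\hb\to P/\hb$ is nonzero, and its target embeds in $H^0(\orb_K,\cV)$. Since $\cV$ is irreducible, the map is surjective over $\orb_K$. Both sides have the same associated cycle, so the kernel has support of dimension less than $n$. It vanishes because $P'/\hb$ is Cohen--Macaulay. Thus $P'\cap\hb P=\hb P'$. As $P'[\hb^{-1}]=P[\hb^{-1}]$, this gives $P'=P$.

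\emph{The associated graded.} Let $L'_Y$ be the microlocalization of $H^0(\Lambda_1,Q_Y)^{fin}$. On $Y\cap\Lambda_1$, the sheaf $L'_Y/\hb$ is a coherent subsheaf of $\overline\cV_Y$. It is a twisted local subsystem by \S\ref{subsec:lattices}. It has full rank because $\AC(M)=[\cV]$, so it equals $\overline\cV_Y$. Taking $\Gamma$-invariants, we see that the sheaf of $\gr^FM$ agrees with $(\rho_*\overline\cV)^\Gamma$ over $\rho(\Lambda_1)$. The rest of its support has codimension at least $2$. A Cohen--Macaulay module equals its sections away from such a subset, so $\gr^FM=H^0(\Lambda_1,\overline\cV)^\Gamma$.

\emph{Unitarity.} Here we use the argument of \cite[\S7.1]{Yu26}. The ideal $\cJ$ is $\theta$-stable \cite[Proposition 7.1.2]{Yu26}, and $\AC(\theta^*M)=\AC(M)$ \cite[Proposition 5.17]{DMB25}. Theorem~\ref{thm:tame} gives $\theta^*M\simeq M$. For a module with real infinitesimal character, this means that $M$ is Hermitian \cite{ALTV20}. Now apply Theorem~\ref{thm:DMB}.
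\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The orbit is tame by Propositions~\ref{prop:A} and~\ref{prop:B}. Theorem~\ref{thm:tame} gives (iii)$\Rightarrow$(ii) and the injectivity of $\AC$. Since $K$ is connected, (ii) implies (i).

Assume (i), and take $L$ and $\cV$ as in Lemma~\ref{lem:M}. By Lemma~\ref{lem:separate}, at most one branch $Y$ through a given wall lies in the support of $L$. Near that wall, $L/\hb\subset j_*\rho^*\cV$ is an $\cO_Y$-module. By \S\ref{subsec:lattices} it is a twisted local system extending $\rho^*\cV$. This proves (iii).

Surjectivity follows from Theorem~\ref{thm:tame} when $\codim(X^{sing},X)\geqslant6$. The three remaining orbits have $\codim(\partial\orb,\overline\orb)=4$, so $\cJ=I_0(\orb)$. If $K\subset G$, every admissible orbit datum on such an orbit is realized, by \cite[Theorem 1.3.1]{LoY23}.
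\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The ideal $\cJ$ is very weakly unipotent. For family (A) this is \cite[Theorem 1.1]{MY25}, and for family (B) it is \cite[Proposition 7.2.2]{Yu26}. Apply Proposition~\ref{prop:hodge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:M}, the associated cycle of any $M\in\Unip_{\torb}(\g,K)$ is admissible. The group $\ker(K\to G)$ acts on $M$ and on its cycle by the same character. By Proposition~\ref{prop:allur}, all the cycles and data in question are unramified. The result follows from Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{proof}

\begin{thebibliography}{LMBM21}
\bibitem[ALTV20]{ALTV20} J.~Adams, M.~van Leeuwen, P.~Trapa, D.~Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).
\bibitem[BMSZ25]{BMSZ25} D.~Barbasch, J.-J.~Ma, B.~Sun, C.-B.~Zhu, \emph{Special unipotent representations of real classical groups: counting and reduction}, J. Eur. Math. Soc. (2025).
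\bibitem[BMSZ26]{BMSZ26} D.~Barbasch, J.-J.~Ma, B.~Sun, C.-B.~Zhu, \emph{Special unipotent representations of real classical groups: construction and unitarity}, J. Amer. Math. Soc. (2026), arXiv:1712.05552.
\bibitem[BT17]{BT17} D.~Barbasch, W.-Y.~Tsai, \emph{Representations associated to small nilpotent orbits for real Spin groups}, arXiv:1702.04841.
\bibitem[Bj93]{Bj93} J.-E.~Bj\"ork, \emph{Analytic $\mathcal D$-modules and applications}, Kluwer, 1993.
\bibitem[CM93]{CM93} D.~Collingwood, W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.
\bibitem[DMB25]{DMB25} D.~Davis, L.~Mason-Brown, \emph{Hodge theory, intertwining functors, and the Orbit Method for real reductive groups}, arXiv:2503.14794.
\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES 24 (1965).
\bibitem[FJLS23]{FJLS23} B.~Fu, D.~Juteau, P.~Levy, E.~Sommers, \emph{Local geometry of special pieces of nilpotent orbits}, arXiv:2308.07398.
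\bibitem[GGM85]{GGM85} A.~Galligo, M.~Granger, Ph.~Maisonobe, \emph{$\mathcal D$-modules et faisceaux pervers dont le support singulier est un croisement normal}, Ann. Inst. Fourier 35 (1985), 1--48.
\bibitem[Hu25]{Hu25} M.~Hu, \emph{On certain Lagrangian subvarieties in minimal resolutions of Kleinian singularities}, arXiv:2504.08717.
\bibitem[Hu26]{Hu26} M.~Hu, \emph{Codimension-4 singularities in nilpotent orbit closures and the symmetric pair $(\mathfrak{gl}_{p+q},\mathfrak{gl}_p+\mathfrak{gl}_q)$}, arXiv:2612.02422.
\bibitem[JLSY26]{JLSY26} D.~Juteau, P.~Levy, E.~Sommers, S.~Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.
\bibitem[KV14]{KV14} M.~Kashiwara, K.~Vilonen, \emph{Microdifferential systems and the codimension-three conjecture}, Ann. of Math. 180 (2014), 573--620.
\bibitem[KP82]{KP82} H.~Kraft, C.~Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982), 539--602.
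\bibitem[LM73]{LM73} J.~Lepowsky, G.~McCollum, \emph{On the determination of irreducible modules by restriction to a subalgebra}, Trans. Amer. Math. Soc. 176 (1973), 45--57.
\bibitem[LY21]{LY21} N.~C.~Leung, S.~Yu, \emph{Equivariant deformation quantization and coadjoint orbit method}, Duke Math. J. 170 (2021), 1781--1850.
\bibitem[Lo21]{Lo21} I.~Losev, \emph{Harish-Chandra bimodules over quantized symplectic singularities}, Transform. Groups 26 (2021), 565--600.
\bibitem[LMBM21]{LMBM21} I.~Losev, L.~Mason-Brown, D.~Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.
\bibitem[LoY23]{LoY23} I.~Losev, S.~Yu, \emph{On Harish-Chandra modules over quantizations of nilpotent orbits}, arXiv:2309.11191.
\bibitem[MY25]{MY25} J.-J.~Ma, S.~Yu, \emph{Weak unipotence and Langlands duality}, arXiv:2510.13523.
\bibitem[MBM23]{MBM23} L.~Mason-Brown, D.~Matvieievskyi, \emph{Unipotent ideals for spin and exceptional groups}, J. Algebra 615 (2023), 358--454.
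\bibitem[Pe14]{Pe14} F.~Petit, \emph{The codimension-three conjecture for holonomic DQ-modules}, arXiv:1406.7074.
\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[Vo91]{Vo91} D.~Vogan, \emph{Associated varieties and unipotent representations}, Progr. Math. 101, Birkh\"auser, 1991, 315--388.
\bibitem[Yu24]{Yu24} S.~Yu, \emph{The enhanced period map and equivariant deformation quantizations of nilpotent orbits}, Acta Math. Sin. (Engl. Ser.) 40 (2024), 885--934.
\bibitem[Yu26]{Yu26} S.~Yu, \emph{Special unipotent representations and the coadjoint orbit method}, arXiv:2607.20144.
\end{thebibliography}

\end{document}
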